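\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath, amssymb, mathtools, amsthm, enumitem}
\usepackage[T1]{fontenc}
\usepackage[margin=2cm]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{theorem}[thm]{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbb{A}}
\newcommand{\kb}{\bar{k}}
\newcommand{\bb}{\mathfrak{b}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Imm}{\operatorname{Imm}}
\newcommand{\Form}{\operatorname{Form}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\E}{\mathrm{E}}

\begin{document}

\title{Non-Stable Vector Bundles and Immersions of Affine Varieties}
\author{Claude}
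\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an algebraic analog of the Smale-Hirsch theorem. Over a field of characteristic zero, an affine variety of dimension $n$, possibly singular, admits an unramified morphism to $\A^m$ with $m>n$ if and only if its module of differentials is generated by $m$ elements. Moreover, the space of such immersions is weakly equivalent to the space of generating $m$-tuples. For smooth varieties, it follows that every stable inverse of the tangent bundle of positive rank is a normal bundle, and that a variety with stably trivial tangent bundle immerses in $\A^{n+1}$. We also enumerate immersions up to regular homotopy.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $k$ be a field of characteristic zero and let $X=\Spec A$ be an affine $k$-variety of dimension $n$. An \emph{immersion} of $X$ in $\A^m$ is an unramified morphism, that is, a row $f=(f_1,\dots,f_m)$ of functions whose differentials generate $\Omega_A=\Omega_{A/k}$. It need not be injective or finite. If $X$ is smooth, a general projection immerses $X$ in $\A^{2n}$. The \emph{immersion problem} asks when a smaller $m$ will do.

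The obvious necessary condition is that $\Omega_A$ be generated by $m$ elements. For smooth $X$ and $m>n$, this says that the stable class of $-\Omega_A$ is represented by a vector bundle of rank $m-n$. In differential topology the corresponding condition is also sufficient, by the theorem of Smale and Hirsch \cite{Sm,Hi}. That theorem turns results on non-stable vector bundles, such as the enumeration formulas of James-Thomas \cite{JT}, into results on manifolds. Gromov and Eliashberg \cite{GE2} proved its holomorphic analog for Stein manifolds.

In algebraic geometry, much is now known about the bundles. Over an algebraically closed field, Murthy \cite{Mur} determined when a bundle of rank $n$ splits off a trivial line bundle, and Asok-Bachmann-Hopkins \cite{ABH} did so in rank $n-1$. The consequences for numbers of generators are drawn in \cite{Mur} and by Asok-Opie-Shin-Syed \cite{AOSS}. Du \cite{Du} carried the James-Thomas enumeration over to $\A^1$-homotopy theory, and Fasel \cite{Fas} proved cancellation in rank $n-1$. In the passage from bundles to morphisms, Bloch-Murthy-Szpiro \cite{BMS} used Segre classes as obstructions to placing $X$ in an affine space of small dimension; see also \cite{Sri} for embeddings. We have not found in the literature a general converse, which would construct algebraic immersions from bundle data.

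\vspace{3mm}

The purpose of this article is to prove that converse in every positive codimension. Our main result is the following (see Theorem \ref{main} for a relative version).

\begin{theorem*}
Let $A$ be a finitely generated $k$-algebra of Krull dimension $n$, and let $m>n$. If $\omega_1,\dots,\omega_m$ generate $\Omega_A$, then there are $f_1,\dots,f_m\in A$ and a product of elementary matrices $\varepsilon\in\E_m(A)$ such that
\[(df_1,\dots,df_m)=(\omega_1,\dots,\omega_m)\,\varepsilon.\]
In particular, $\Spec A$ immerses in $\A^m$ if and only if $\Omega_A$ is generated by $m$ elements.
\end{theorem*}

Here $A$ need not be smooth or reduced, and $k$ need not be algebraically closed. The condition $m>n$ cannot be dropped (Remark \ref{sharp}). A generating row of $1$-forms is called a \emph{formal immersion}. Using families over the algebraic simplices, immersions and formal immersions form simplicial sets $\Imm(X,\A^m)$ and $\Form(X,\A^m)$. The full Smale-Hirsch theorem holds for them (Theorem \ref{param}).

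\begin{theorem*}
For $X=\Spec A$ and $m>n$ as above, the map $d\colon\Imm(X,\A^m)\to\Form(X,\A^m)$ is a weak equivalence.
\end{theorem*}

For smooth varieties, the immersion problem thus becomes a problem on non-stable vector bundles. We obtain the following consequences in \S\ref{s:exist} and \S\ref{s:enum}. Write $c(\Omega_A)^{-1}=1+s_1(X)+s_2(X)+\cdots$ in the Chow ring.

\begin{theorem*}
Let $X=\Spec A$ be smooth and connected of dimension $n$.
\begin{enumerate}[label=\emph{(\arabic*)}]
\item A projective module $Q$ of rank $c\geqslant1$ is the conormal module of an immersion $X\to\A^{n+c}$ if and only if $Q\oplus\Omega_A$ is stably free. In particular, if the tangent bundle is stably trivial, then $X$ immerses in $\A^{n+1}$.
\item Let $k$ be algebraically closed. For $n\geqslant2$, $X$ immerses in $\A^{2n-1}$ if and only if $s_n(X)=0$. For $n\geqslant3$, it immerses in $\A^{2n-2}$ if and only if $s_{n-1}(X)=0$ and $s_n(X)=0$.
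\item For $Q$ as in \emph{(1)} with $c\geqslant2$ and $n\geqslant1$, the regular homotopy classes of immersions with conormal module $Q$ are in bijection with $\operatorname{coker}(\Aut(Q)\to\mathrm{K}_1(A))$.
\item If $\Omega_A$ is free and $n\geqslant2$, the regular homotopy classes of immersions $X\to\A^{2n}$ are in bijection with $\mathrm{H}^n(X;\mathbf{K}^{\mathrm{M}}_{n+1})$ for $n$ odd, and with $\mathrm{H}^n(X;\mathbf{K}^{\mathrm{MW}}_{n+1})$ for $n$ even.
\end{enumerate}
\end{theorem*}

The plan of the proof is the \emph{removal of singularities} of Gromov-Eliashberg \cite{GE1,GE2}, \cite[\S2.1]{Gro}: one replaces the forms $\omega_i$ by exact forms, one at a time. The smooth and holomorphic arguments rely on small perturbations and on extending nowhere vanishing functions from a subvariety. Neither is available for polynomials. A small perturbation of a regular function usually creates new zeros, and an affine variety has very few units.

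We therefore allow only elementary operations, and solve the congruence $df\equiv\omega_i$ modulo the other forms exactly. This is a first order linear equation along the locus where the other forms fail to generate. Integration by parts solves it, provided that no formal trajectory of the equation stays inside the locus. The idea of inverting an under-determined operator by a differential operator is also Gromov's \cite[\S2.3.8]{Gro}. What remains is to exclude such trajectories at every step, although a form which is already exact can no longer be moved freely. We do this by maintaining the bound
\[\text{every fiber of }(f_1,\dots,f_j)\text{ has dimension at most }m-1-j.\]
This bound is exactly what a count of jets needs in order to exclude trajectories. In turn, the absence of trajectories provides enough solutions $f_{j+1}$ to restore the bound at the next step.

\vspace{3mm}

The article is organized as follows. In \S2 we fix notation and give a criterion for weak equivalence. In \S3 we solve the differential equation, and in \S4 we prove the two general position statements. The main theorem is proved in \S5, and its parametric form in \S6. These sections are elementary. The last two sections combine them with known results on projective modules and $\A^1$-homotopy theory.

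\section{Some basic constructions for differentials and simplicial sets}

Throughout, $k$ is a field of characteristic zero, and an \emph{algebra} is a finitely generated commutative $k$-algebra. Points are $\kb$-points, and dimensions are counted over $\kb$. If $H$ is a finite dimensional $k$-vector space, a property holds for \emph{general} $h\in H$ if it holds on a dense open subset of $H\otimes\kb$. Such a subset meets $H$, because $k$ is infinite.

Let $B\to A$ be a homomorphism of algebras. Write $\pi\colon X\to S$ for the morphism of spectra and put $\Omega=\Omega_{A/B}$. The differential $d\colon A\to\Omega$ is $B$-linear.

\begin{definition}
A \emph{formal immersion} over $S$ is a row $\omega=(\omega_1,\dots,\omega_m)$ which generates $\Omega$. An \emph{immersion} over $S$ is a row $f\in A^m$ such that $df$ is a formal immersion.
\end{definition}

If $f$ is an immersion, then $(\pi,f)\colon X\to S\times\A^m$ is unramified, hence quasi-finite. The group $\GL_m(A)$ acts on formal immersions on the right. For an ideal $\mathfrak a\subset A$, we denote by $\E_m(\mathfrak a)$ the group generated by the elementary matrices with off-diagonal entry in $\mathfrak a$. Adding to one entry of a row an $\mathfrak a$-linear combination of the other entries is the action of an element of $\E_m(\mathfrak a)$.

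An \emph{arc} is a $k$-algebra homomorphism $\gamma\colon A\to\kb[[t]]$ with $\gamma(B)\subset\kb$. Thus an arc always lies in a fiber of $\pi$. It induces a map
\[\gamma^*\colon\Omega\to\kb[[t]]\,dt,\qquad a\,db\mapsto\gamma(a)\gamma(b)'\,dt.\]
We have $\gamma^*db=0$ if and only if $b$ is constant along $\gamma$. An arc which factors through a zero-dimensional subscheme is constant, and then $\gamma^*=0$.

\vspace{3mm}

Now let $X=\Spec A$ be a scheme over $k$, and fix $m$. For an algebra $R$, let $\Imm(R)$ and $\Form(R)$ be the sets of immersions and formal immersions of length $m$ of $X\times\Spec R$ over $\Spec R$. With $k[\Delta^i]=k[t_0,\dots,t_i]/(\sum t_j-1)$, we put
\[\Imm(X,\A^m)=\Imm(k[\Delta^\bullet]),\qquad\Form(X,\A^m)=\Form(k[\Delta^\bullet]).\]
The elements of $\pi_0\Imm(X,\A^m)$ are the \emph{regular homotopy classes} of immersions.

Let $\bb\subset R$ be an ideal. A \emph{lifting problem} over $(R,\bb)$ is a pair $(\omega,g)\in\Form(R)\times\Imm(R/\bb)$ such that $\omega$ reduces to $dg$. It is \emph{solved} if it has the form $(df,f\bmod\bb)$ for some $f\in\Imm(R)$. A \emph{homotopy} of lifting problems is a lifting problem over $(R[t],\bb[t])$; it joins its values at $t=0$ and $t=1$.

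\begin{prop}\label{crit}
Assume that every lifting problem is joined to a solved one by a chain of homotopies. Then $d\colon\Imm(X,\A^m)\to\Form(X,\A^m)$ is a weak equivalence.
\end{prop}
\begin{proof}
For a finite ordered simplicial complex $\Sigma$, let $k[\Sigma]=\operatorname{Hom}(\Sigma,k[\Delta^\bullet])$ be its ring of piecewise polynomial functions. It embeds in the product of the rings of the simplices of $\Sigma$, and this product is finite over the subalgebra generated by the barycentric coordinates. So $k[\Sigma]$ is finitely generated, and its spectrum is covered by the simplices. For a subcomplex $\Sigma'$, the restriction $k[\Sigma]\to k[\Sigma']$ is surjective, since $k[\Delta^\bullet]$ is a contractible Kan complex. Let $\bb$ be its kernel.

Tensoring over $k$ commutes with finite limits, and generation of a module can be checked at points. Hence simplicial maps from $\Sigma$ to $\Imm(X,\A^m)$ are the same as elements of $\Imm(k[\Sigma])$, and likewise for $\Form$. It follows that a commutative square from $\Sigma'\hookrightarrow\Sigma$ to the map $d$ is a lifting problem over $(k[\Sigma],\bb)$. It is solved exactly when the square has a diagonal filler. Through $k[\Sigma][t]\to k[\Sigma\times\Delta^1]$, a homotopy of lifting problems gives a homotopy of squares.

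By simplicial approximation \cite[Chapter III, \S4]{GJ}, every relative homotopy class of $|d|$ is represented by a square in which $(\Sigma,\Sigma')$ is an iterated subdivision of $(\Delta^i,\partial\Delta^i)$, $i\geqslant0$. By assumption, all these classes are trivial.
\end{proof}

\section{Tools from differential algebra}

We return to a homomorphism $B\to A$, with $\Omega=\Omega_{A/B}$. Let $\alpha_1,\dots,\alpha_q,\omega$ generate $\Omega$, and let $N\subset\Omega$ be the submodule generated by the $\alpha_i$.

\begin{definition}
An arc $\gamma$ is \emph{characteristic} for $(\alpha;\omega)$ if $\gamma^*\alpha_i=0$ for all $i$ and $\gamma^*\omega=dt$.

A $k$-subspace $K\subset A$ is \emph{interpolating} if the evaluation map $K\otimes\kb\to\kb^{\,s+1}$ is surjective for any distinct points $x_0,\dots,x_s$ of $X$.
\end{definition}

By a \emph{partition} of a scheme we mean a decomposition of its extension to $\kb$ into finitely many reduced locally closed subschemes, called \emph{strata}.

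\begin{prop}\label{solve}
Assume that $X$ has a partition such that no characteristic arc factors through a stratum. Then:
\begin{enumerate}[label=\emph{(\arabic*)}]
\item $\Omega=dA+N$;
\item the $B$-submodule $K=\{h\in A: dh\in N\}$ is interpolating.
\end{enumerate}
\end{prop}
\begin{proof}
The module $\Omega/N$ is generated by $\omega$. So there are an ideal $J\subset A$ and a surjection $\lambda\colon\Omega\to A/J$ with kernel $N$ and $\lambda(\omega)=1$. Put $D=\lambda\circ d\colon A\to A/J$. This is a $B$-derivation with kernel $K$, and (1) says that it is surjective.

Write $A$ as a quotient of $P=B[y_1,\dots,y_u]$, and let $I\subset P$ be the preimage of $J$. By lifting the elements $D(y_i)$, we obtain a $B$-derivation $v\colon P\to P$ which induces $D$. Let $I_\infty$ be the ideal generated by all $v^r(h)$, with $h\in I$ and $r\geqslant0$. It is stable under $v$.

We claim that $I_\infty=P$. Otherwise $I_\infty$ defines a non-empty closed subset $W$ of $X_{\kb}$. For a point $x\in W$, put
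\[\gamma_x(p)=\sum_{r\geqslant0}(v^rp)(x)\,\frac{t^r}{r!}\qquad(p\in P).\]
By the Leibniz rule this is a ring homomorphism. It sends $B$ to constants, kills $I_\infty$, and satisfies $\gamma_x(vp)=\gamma_x(p)'$. Hence $\gamma_x$ is an arc which factors through $W$ and through $\Spec A/J$. The identity $\gamma_x^*\eta=\gamma_x(\lambda(\eta))\,dt$ holds for exact $\eta$, and therefore for all $\eta\in\Omega$. So $\gamma_x$ is characteristic. Some stratum contains a non-empty open subset of $W$. If $x$ lies in this open subset, then $\gamma_x$ factors through the stratum, contrary to the assumption. This proves the claim.

We can thus write $1=\sum_l a_l\,v^{r_l}(h_l)$ with $a_l\in P$ and $h_l\in I$. For $p,h\in P$ and $r\geqslant0$ there is the formula of integration by parts
\[p\,v^r(h)=v\Big(\sum_{i=0}^{r-1}(-1)^iv^i(p)\,v^{r-1-i}(h)\Big)+(-1)^rv^r(p)\,h.\]
Define an operator $G\colon P\to P$ by
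\begin{equation}\label{green}
G(p)=\sum_l\sum_{i=0}^{r_l-1}(-1)^i\,v^i(a_lp)\,v^{r_l-1-i}(h_l).
\end{equation}
Applying the formula to the pairs $(a_lp,h_l)$ and summing, we get $v(G(p))\equiv p\pmod I$ for every $p$. This proves (1).

For (2), extend $v$ and $G$ to $P\otimes\kb$. Let $x_0,\dots,x_s$ be distinct points of $X$, with maximal ideals $\mathfrak m_j\subset P\otimes\kb$, and let $c_0,\dots,c_s\in\kb$. Take $r\geqslant1$ with $r\geqslant r_l$ for all $l$, and choose $p$ with $p\equiv c_j\pmod{\mathfrak m_j^{r+1}}$ for all $j$. Put $h=p-G(vp)$. Then $vh\in I\otimes\kb$, so the image of $h$ in $A\otimes\kb$ lies in $K\otimes\kb$. A derivation lowers the $\mathfrak m_j$-adic order by at most one. Hence $vp\in\mathfrak m_j^r$, and (\ref{green}) gives $G(vp)\in\mathfrak m_j$. Thus $h(x_j)=c_j$.
\end{proof}

\section{General position of forms and functions}

We keep the notation $\pi\colon X\to S$ and put $\nu=\dim X$. Fix an ideal $\bb\subset B$, and let $X_0=\pi^{-1}(V(\bb))$. All our modifications will be trivial modulo $\bb$. A reader interested only in the existence of immersions may take $\bb=B$, so that $X_0$ is empty. In both propositions below,
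\[\varphi=(\pi,f_1,\dots,f_j)\colon X\to S\times\A^j\]
is a morphism all of whose fibers have dimension at most $e$.

The first result says that $e$ general forms leave no room for a characteristic arc in these fibers.

\begin{prop}\label{forms}
Let $e\geqslant0$ and $\eta_1,\dots,\eta_e,\omega\in\Omega$. There are $a_1,\dots,a_e\in\bb A$ and a partition of $X\setminus X_0$ such that no arc $\gamma$ factoring through a stratum satisfies
\begin{equation}\label{bad}
\varphi\text{ is constant along }\gamma,\qquad\gamma^*\omega=dt,\qquad\gamma^*(\eta_i+a_i\omega)=0\quad(1\leqslant i\leqslant e).
\end{equation}
\end{prop}
\begin{proof}
By generic smoothness and noetherian induction, we can choose the partition so that, on each stratum $T$, the fibers of $\varphi|_T$ are smooth of a constant dimension $e_T\leqslant e$. If $e_T=0$, no arc in $T$ satisfies the first two conditions. So we need only consider strata with $e_T\geqslant1$.

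For $r\geqslant1$, let $\mathcal J_r$ be the variety of jets $\gamma\colon\Spec\kb[t]/(t^{r+1})\to T$ along which $\varphi$ is constant and which satisfy $\gamma^*\omega\equiv dt\pmod{t^r}$. Put $\mathcal J_0=T$. We claim that the non-empty fibers of the truncation $\mathcal J_{r+1}\to\mathcal J_r$ have dimension $e_T-1$. Let $x$ be the center of a jet in such a fiber, and let $\tau$ be the tangent space at $x$ of the fiber of $\varphi|_T$. Then $\omega|_\tau\neq0$, since $\omega$ takes the value $1$ on the velocity of the jet. The extensions of a given $r$-jet to an $(r+1)$-jet in the smooth fiber of $\varphi|_T$ form a torsor under $\tau$. Translation by $\xi\in\tau$ changes the coefficient of $t^r\,dt$ in $\gamma^*\omega$ by $(r+1)\,\omega(\xi)$. So the condition on this coefficient defines an affine hyperplane, which proves the claim. Therefore
\[\dim\mathcal J_r\leqslant\nu+r(e-1).\]

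Take $r=\nu+1$. Fix finite sets of generators of the $k$-algebra $A$ and of the ideal $\bb$. Let $H\subset\bb A$ be the span of the products of a generator of $\bb$ with a monomial of degree less than $r$ in the generators of $A$. Let $\gamma\in\mathcal J_r$. Since $\gamma$ has non-zero velocity, one of the generators of $A$ restricts to a constant plus a uniformizer. Since $T$ is disjoint from $X_0$, one of the generators of $\bb$ restricts to a non-zero constant. Hence $\gamma$ maps $H\otimes\kb$ onto $\kb[t]/(t^r)$. The congruences
\[\gamma^*\eta_i+\gamma(a_i)\,dt\equiv0\pmod{t^r}\qquad(1\leqslant i\leqslant e)\]
thus define an affine subspace of codimension $re$ in the space $H^e\otimes\kb$ of all $a=(a_1,\dots,a_e)$. The pairs $(\gamma,a)$ which satisfy them form a variety of dimension at most
\[\nu+r(e-1)+\dim H^e-re=\dim H^e-1.\]
This variety does not dominate $H^e\otimes\kb$. An arc satisfying (\ref{bad}) truncates to such a pair, and there are finitely many strata. So a general $a\in H^e$ has the required property.
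\end{proof}

The second result says that an interpolating space is large enough to lower the dimension of all fibers at once.

\begin{prop}\label{functions}
Let $e\geqslant1$, let $f\in A$, and let $K\subset A$ be an interpolating $B$-submodule. There is a finite dimensional subspace $H_0\subset\bb K$ with the following property. For every finite dimensional $H$ with $H_0\subset H\subset\bb K$ and for general $h\in H$, all fibers of $(\varphi,f+h)$ on $X\setminus X_0$ have dimension at most $e-1$.
\end{prop}
\begin{proof}
Let $C$ be the variety of tuples $(x_0,\dots,x_\nu)$ of distinct points of $X\setminus X_0$ lying in one fiber of $\varphi$. Then $\dim C\leqslant\nu+\nu e$. For each such tuple, some element of $\bb$ takes the same non-zero value at all the $x_i$. Hence the evaluation map $\bb K\otimes\kb\to\kb^{\,\nu+1}$ is surjective. For a fixed finite dimensional subspace, surjectivity is an open condition on $C$. Since $C$ is noetherian, one subspace $H_0$ works at all points of $C$, and so does any larger $H$.

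The equations
\[(f+h)(x_0)=\dots=(f+h)(x_\nu)\]
then impose $\nu$ independent affine conditions on $h$ at each point of $C$. They define a subvariety of $C\times(H\otimes\kb)$ of dimension at most $\nu e+\dim H$. So for general $h$, the set of their solutions in $C$ has dimension at most $\nu e$. If a fiber of $(\varphi,f+h)$ on $X\setminus X_0$ had dimension at least $e$, the tuples of distinct points in it would give a set of solutions of dimension at least $(\nu+1)e>\nu e$.
\end{proof}

\section{Algebraic approach to removing singularities}

\begin{definition}
A row $g\in A^m$ is \emph{in good position} over a closed subset $S_0\subset S$ if, for each $i$, the morphism
\[(\pi,g_1,\dots,\widehat{g_i},\dots,g_m)\colon X\to S\times\A^{m-1}\]
is quasi-finite on $\pi^{-1}(S_0)$.
\end{definition}

\begin{theorem}\label{main}
Let $B\to A$ be a homomorphism of algebras such that all fibers of $\pi\colon X\to S$ have dimension less than $m$. Let $\omega\in\Omega^m$ be a formal immersion over $S$.
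\begin{enumerate}[label=\emph{(\arabic*)}]
\item There are an immersion $f$ over $S$ and $\varepsilon\in\E_m(A)$ with $df=\omega\varepsilon$.
\item Let $\bb\subset B$ be an ideal. Assume that $\omega\equiv dg\pmod{\bb\Omega}$, where $g\in A^m$ is in good position over $V(\bb)$. Then we can choose $f\equiv g\pmod{\bb A}$ and $\varepsilon\in\E_m(\bb A)$.
\end{enumerate}
\end{theorem}
\begin{proof}
Statement (1) is the case $\bb=B$, $g=0$ of (2). We prove by induction on $j$, for $0\leqslant j\leqslant m$, that the $\E_m(\bb A)$-orbit of $\omega$ contains a row
\[(df_1,\dots,df_j,\omega_{j+1}',\dots,\omega_m')\]
such that:
\begin{enumerate}[label=(\alph*)]
\item $f_i\equiv g_i\pmod{\bb A}$ for $i\leqslant j$;
\item if $j<m$, all fibers of $\varphi_j=(\pi,f_1,\dots,f_j)$ have dimension at most $m-1-j$.
\end{enumerate}
Every row in this orbit generates $\Omega$ and is congruent to $dg$ modulo $\bb\Omega$. For $j=0$, condition (b) is the hypothesis on $\pi$. The case $j=m$ is the theorem.

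Suppose that such a row is given for some $j<m$. Put $e=m-1-j$ and $\theta=\omega'_{j+1}$. Exactly $e$ entries follow $\theta$; call them $\eta_1,\dots,\eta_e$.

\emph{Step 1: excluding characteristic arcs.} By (b), we can apply Proposition \ref{forms} to $\varphi_j$, the $\eta_i$ and $\theta$. We obtain elements $a_i\in\bb A$ and a partition of $X\setminus X_0$. Replace each $\eta_i$ by $\eta_i+a_i\theta$, which does not change the orbit. Let
\[\alpha=(df_1,\dots,df_j,\eta_1+a_1\theta,\dots,\eta_e+a_e\theta)\]
be the row of all entries other than $\theta$, and let $N$ be the submodule they generate.

An arc which is characteristic for $(\alpha;\theta)$ satisfies (\ref{bad}), with $\theta$ in place of $\omega$. So it does not factor through a stratum of $X\setminus X_0$. Suppose that it factors through $X_0$. Then $\gamma^*$ kills $\bb\Omega$, so $\gamma^*dg_i=0$ for all $i\neq j+1$. As $g$ is in good position, $\gamma$ lies in a zero-dimensional fiber, contradicting $\gamma^*\theta=dt$. We add $X_0$, with its reduced structure, as one more stratum. Proposition \ref{solve} now applies: $\Omega=dA+N$, and $K=\{h:dh\in N\}$ is interpolating.

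\emph{Step 2: making $\theta$ exact.} Write $\theta-dg_{j+1}=\sum_lb_l\theta_l$ with $b_l\in\bb$ and $\theta_l\in\Omega$. Choose $u_l\in A$ with $du_l-\theta_l\in N$, and put $f=g_{j+1}+\sum_lb_lu_l$. Since $d$ is $B$-linear, we have $df-\theta\in\bb N$. More generally,
\[d(f+h)-\theta\in\bb N\qquad\text{for all }h\in\bb K.\]
So for any $h\in\bb K$, replacing $\theta$ by $d(f+h)$ is the action of an element of $\E_m(\bb A)$. Moreover, $f_{j+1}=f+h$ satisfies (a).

\emph{Step 3: restoring the bound on fibers.} If $e=0$, then $j+1=m$ and we take $h=0$. If $e\geqslant1$, Proposition \ref{functions} gives $h\in\bb K$ such that the fibers of $\varphi_{j+1}=(\varphi_j,f+h)$ on $X\setminus X_0$ have dimension at most $e-1$. On $X_0$, the map $\varphi_{j+1}$ agrees with $(\pi,g_1,\dots,g_{j+1})$. By good position, the $e-1$ functions $g_{j+2},\dots,g_{m-1}$ map each of its fibers there quasi-finitely to $\A^{e-1}$. So these fibers also have dimension at most $e-1$. This proves (b) for $j+1$ and completes the induction.
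\end{proof}

For $B=k$, statement (1) is the first theorem of the introduction.

\begin{remark}\label{sharp}
The theorem fails in codimension zero, in every dimension $n\geqslant1$. Let $X$ be the complement of an irreducible ample divisor in a complex abelian variety of dimension $n$. Then $\Omega_A$ is free, and all units of $A$ are constant. If $f\colon X\to\A^n$ were an immersion, the exact form $df_1\wedge\dots\wedge df_n$ would be a non-zero constant multiple of the invariant volume form. But a non-zero holomorphic form on a smooth projective variety is not exact on any dense Zariski open subset \cite[\S3.2]{Del}.

Statement (1) also fails in characteristic $p$: for $A=k[x]/(x^p)$ and $m=1$, the generator $(1+x^{p-1})\,dx$ is not exact. We do not know whether the existence criterion for immersions remains true in characteristic $p$.
\end{remark}

\begin{remark}
We do not claim that the immersions constructed here are finite. The relative theorem does give a criterion for this. Let $\pi\colon X\to\A^n$ be finite, and suppose that $\Omega_{X/\A^n}$ is generated by $c\geqslant1$ elements. Then Theorem \ref{main}, with $S=\A^n$, lifts $\pi$ to a finite immersion $X\to\A^{n+c}$.
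\end{remark}

\section{Application to spaces of immersions}

In this section $X=\Spec A$ has dimension $n<m$. For an algebra $R$, we write $A_R=A\otimes_kR$. An element $g(t)\in\Imm(R[t])$ is an \emph{elementary homotopy} if
\[dg(t)=dg(0)\,\varepsilon(t)\qquad\text{for some }\varepsilon(t)\in\E_m(tA_R[t]).\]

\begin{prop}\label{good}
Every $g\in\Imm(R)$ is joined by two successive elementary homotopies to an immersion in good position over $S=\Spec R$.
\end{prop}
\begin{proof}
We first arrange that $(\pi,g_1,\dots,g_{m-1})$ is quasi-finite on $X\times S$. Put $s=\dim S+n$. For polynomials $p_1,\dots,p_{m-1}\in k[z]$ of degree at most $s$, set
\[g_i'=g_i+p_i(g_m)\qquad(i<m).\]
Let $C$ be the variety of tuples $(x_0,\dots,x_s)$ of points in one fiber of $\pi$ at which $g_m$ takes distinct values. Then $\dim C\leqslant\dim S+(s+1)n$. By Lagrange interpolation, the equations
\[g_i'(x_0)=\dots=g_i'(x_s)\qquad(i<m)\]
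impose $s(m-1)\geqslant sn$ independent affine conditions on $(p_i)$ at each point of $C$. So for general $(p_i)$, their solutions in $C$ form a set of dimension at most $\dim S+n=s$.

Suppose that a fiber of $(\pi,g_1',\dots,g_{m-1}')$ contains an irreducible curve. The function $g_m$ is not constant on this curve, since $(\pi,g)$ is quasi-finite. Tuples of points on the curve then give a set of solutions of dimension $s+1$, a contradiction. Thus $(\pi,g_1',\dots,g_{m-1}')$ is quasi-finite. Replacing $p_i$ by $tp_i$ gives an elementary homotopy from $g$ to $g'=(g_1',\dots,g_{m-1}',g_m)$.

Now no arc is characteristic for $(dg_1',\dots,dg_{m-1}';dg_m)$. By Proposition \ref{solve}, the module
\[K=\Big\{h\in A_R:dh\in\sum_{i<m}A_R\,dg_i'\Big\}\]
is interpolating. For each $i<m$, the morphism $(\pi,g_1',\dots,\widehat{g_i'},\dots,g_{m-1}')$ has fibers of dimension at most $1$. Apply Proposition \ref{functions} to these $m-1$ morphisms, with $e=1$, $\bb=R$ and one common subspace $H\subset K$. For general $h\in H$, each of them becomes quasi-finite when $g_m+h$ is adjoined. So $(g_1',\dots,g_{m-1}',g_m+h)$ is in good position. The row $(g_1',\dots,g_{m-1}',g_m+th)$ is an elementary homotopy, by the definition of $K$.
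\end{proof}

\begin{theorem}\label{param}
Let $X$ be an affine scheme of finite type over $k$, and let $m>\dim X$. Then
\[d\colon\Imm(X,\A^m)\to\Form(X,\A^m)\]
is a weak equivalence. In particular, two immersions are regularly homotopic if and only if their differentials are homotopic as formal immersions.
\end{theorem}
\begin{proof}
We verify the assumption of Proposition \ref{crit}. Let $(\omega,g)$ be a lifting problem over $(R,\bb)$. Let $g(t)$ be an elementary homotopy over $R/\bb$ starting at $g$, with matrix $\varepsilon(t)$. By lifting its elementary factors, we lift $\varepsilon(t)$ to $\tilde\varepsilon(t)\in\E_m(tA_R[t])$. Then $(\omega\tilde\varepsilon(t),g(t))$ is a homotopy of lifting problems starting at $(\omega,g)$. By Proposition \ref{good}, we may therefore assume that $g$ is in good position over $\Spec R/\bb$.

Lift $g$ to a row with entries in $A_R$, and apply Theorem \ref{main}(2) to $R\to A_R$. We obtain $f\in\Imm(R)$ lifting $g$, with $df=\omega\varepsilon$ and $\varepsilon\in\E_m(\bb A_R)$. Multiply the off-diagonal entry of each elementary factor of $\varepsilon$ by $t$. This gives a matrix $\varepsilon'(t)\equiv1\pmod\bb$ with $\varepsilon'(0)=1$ and $\varepsilon'(1)=\varepsilon$. Hence $(\omega\varepsilon'(t),g)$ is a homotopy from $(\omega,g)$ to the solved problem $(df,g)$.
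\end{proof}

\section{Application to the immersion problem for smooth varieties}\label{s:exist}

From now on, $X=\Spec A$ is smooth and connected of dimension $n\geqslant1$. The \emph{conormal module} of an immersion $f\colon X\to\A^m$ is the kernel of $df\colon A^m\to\Omega_A$. It is projective of rank $m-n$. We use two classical results \cite[Chapter IV]{Bass}. A projective $A$-module of rank greater than $n$ has a free summand of rank one (Serre), and it is free if it is stably free (Bass).

\begin{theorem}\label{normal}
Let $Q$ be a projective $A$-module of rank $c\geqslant1$. Then $Q$ is isomorphic to the conormal module of an immersion $X\to\A^{n+c}$ if and only if $Q\oplus\Omega_A$ is stably free.
\end{theorem}
\begin{proof}
The condition is necessary, since $df$ splits. If it holds, then $Q\oplus\Omega_A\cong A^{n+c}$ by Bass' theorem. The projection to $\Omega_A$ is a formal immersion $\omega$ with kernel $Q$. By Theorem \ref{main}, there is an immersion $f$ with $df=\omega\varepsilon$, and the kernel of $\omega\varepsilon$ is isomorphic to $Q$.
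\end{proof}

\begin{corollary}
\begin{enumerate}[label=\emph{(\arabic*)}]
\item If the tangent bundle of $X$ is stably trivial, then $X$ immerses in $\A^{n+1}$. This applies to smooth complete intersections in affine space, to connected linear algebraic groups, and to affine open subsets of abelian varieties.
\item Let $c\geqslant1$ and $r\geqslant0$. Then $X$ immerses in $\A^{n+c}$ if and only if $X\times\A^r$ immerses in $\A^{n+r+c}$.
\end{enumerate}
\end{corollary}
\begin{proof}
For (1), take $Q=A$. For the non-trivial implication in (2), take for $Q$ the restriction to $X\times\{0\}$ of the conormal module of an immersion of $X\times\A^r$.
\end{proof}

\begin{corollary}
Assume that $k$ is algebraically closed.
\begin{enumerate}[label=\emph{(\arabic*)}]
\item For $n\geqslant2$, $X$ immerses in $\A^{2n-1}$ if and only if $s_n(X)=0$ in $\mathrm{CH}^n(X)$.
\item For $n\geqslant3$, $X$ immerses in $\A^{2n-2}$ if and only if $s_n(X)=0$ and $s_{n-1}(X)=0$.
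\end{enumerate}
\end{corollary}
\begin{proof}
If $Q\oplus\Omega_A$ is stably free, then $c_i(Q)=s_i(X)$ for all $i$. Chern classes vanish above the rank, so the conditions are necessary.

Conversely, Serre's theorem gives such a module $Q$ of rank $n$. By Murthy's theorem \cite{Mur}, a projective module of rank $n$ with $c_n=0$ has a free summand of rank one. So if $s_n(X)=0$, then $Q\cong Q'\oplus A$, and we apply Theorem \ref{normal} to $Q'$. By the theorem of Asok-Bachmann-Hopkins \cite{ABH}, over an algebraically closed field of characteristic zero a projective module of rank $n-1$ with $c_{n-1}=0$ has a free summand of rank one. So if also $s_{n-1}(X)=0$, then $Q'\cong Q''\oplus A$, and we apply Theorem \ref{normal} to $Q''$.
\end{proof}

The corresponding statements on the number of generators of $\Omega_A$ are those of \cite{Mur,AOSS}. What Theorem \ref{main} adds is that the generators can be chosen exact.

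\section{Application to enumerating immersions}\label{s:enum}

We need the following results on the smooth algebra $A$.
\begin{itemize}
\item Finitely generated projective $A[t]$-modules are extended from $A$ (Lindel \cite{Lin}).
\item For $m\geqslant3$, a matrix $\sigma(t)\in\GL_m(A[t])$ with $\sigma(0)=1$ lies in $\E_m(A[t])$ (Vorst \cite{Vor}), and $\E_m(A)$ is normal in $\GL_m(A)$ (Suslin \cite{Sus}).
\item For $m\geqslant n+2$, we have $\GL_m(A)/\E_m(A)=\mathrm{K}_1(A)$ (Bass-Vaserstein \cite{Bass,Vas}).
\end{itemize}

\begin{theorem}\label{enum}
Let $m\geqslant\max(n+1,3)$.
\begin{enumerate}[label=\emph{(\arabic*)}]
\item The regular homotopy classes of immersions $X\to\A^m$ are in bijection with the $\E_m(A)$-orbits of surjections $A^m\to\Omega_A$.
\item Fix an isomorphism $A^m\cong Q\oplus\Omega_A$. The classes with conormal module isomorphic to $Q$ are in bijection with $\Aut(Q)\backslash\GL_m(A)/\E_m(A)$. For $m\geqslant n+2$, this set is $\operatorname{coker}(\Aut(Q)\to\mathrm{K}_1(A))$.
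\end{enumerate}
\end{theorem}
\begin{proof}
For (1), by Theorem \ref{param} we have to compute $\pi_0\Form(X,\A^m)$. Rows in one $\E_m(A)$-orbit are homotopic. Conversely, let $\omega(t)\colon A[t]^m\to\Omega_A[t]$ be surjective. It splits, and its kernel is extended by Lindel's theorem. So $\omega(t)=\omega(0)\sigma(t)$ for some $\sigma(t)\in\GL_m(A[t])$. Replacing $\sigma(t)$ by $\sigma(0)^{-1}\sigma(t)$, we may assume that $\sigma(0)=1$. By Vorst's theorem, $\sigma(1)\in\E_m(A)$.

For (2), the surjections with kernel isomorphic to $Q$ form a single $\GL_m(A)$-orbit. The stabilizer of the projection $Q\oplus\Omega_A\to\Omega_A$ is $\operatorname{Hom}(\Omega_A,Q)\rtimes\Aut(Q)$. Each element of the first factor is joined to $1$ by a line, so it lies in the normal subgroup $\E_m(A)$ by Vorst's theorem. This gives the double coset description. The last assertion follows from stability for $\mathrm{K}_1$.
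\end{proof}

\begin{remark}
By Theorem \ref{normal}, the conormal modules which occur are exactly the representatives of rank $m-n$ of the stable class $\xi$ of $-\Omega_A$. These are the sets studied in \cite{Du}. For instance, let $m=2n$ with $n\geqslant3$ odd. By \cite[Theorem 6.1]{Du}, the isomorphism classes of conormal modules of immersions $X\to\A^{2n}$ are in bijection with the cokernel of the homomorphism
\[\Delta(c_{n+1},\xi)\colon\mathrm{K}_1(X)\to\mathrm{H}^n(X;\mathbf{K}^{\mathrm{M}}_{n+1})\]
defined there. The next theorem shows that, when $\Omega_A$ is free, the target of this homomorphism enumerates the immersions themselves.
\end{remark}

We write $\mathrm{RMap}$ for the derived mapping space in $\A^1$-homotopy theory.

\begin{theorem}
Assume that $\Omega_A$ is free. For $m>n$, a choice of basis gives a weak equivalence
\[\Imm(X,\A^m)\simeq\mathrm{RMap}(X,\GL_m/\GL_{m-n}).\]
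If $n\geqslant2$, then
\[\pi_0\Imm(X,\A^{2n})\cong\begin{cases}\mathrm{H}^n(X;\mathbf{K}^{\mathrm{MW}}_{n+1}),&n\text{ even};\\ \mathrm{H}^n(X;\mathbf{K}^{\mathrm{M}}_{n+1}),&n\text{ odd}.\end{cases}\]
\end{theorem}
\begin{proof}
Let $V$ be the variety of $n\times m$ matrices of rank $n$. The basis identifies $\Form(X,\A^m)$ with the simplicial set $V(X\times\Delta^\bullet)$. We have $V=\GL_m/\Gamma$, where $\Gamma$ is a semidirect product of $\GL_{m-n}$ and a vector group.

We use the following result of Asok-Hoyois-Wendt \cite[Theorem 2.4.2]{AHW}. Let $\Gamma$ be a smooth closed subgroup of a smooth algebraic group $G$. Assume that $G\to G/\Gamma$ is Nisnevich locally split and that $\mathrm{H}^1_{\mathrm{Nis}}(-,\Gamma)$ is $\A^1$-invariant on smooth affine schemes. Then $(G/\Gamma)(X\times\Delta^\bullet)$ computes $\mathrm{RMap}(X,G/\Gamma)$ for smooth affine $X$. In our case the quotient map is Zariski locally split. On affine schemes, $\Gamma$-torsors are classified by vector bundles of rank $m-n$, so the second assumption is Lindel's theorem. Finally, $\GL_m/\GL_{m-n}\to V$ is an affine space bundle, hence an $\A^1$-weak equivalence. Theorem \ref{param} now gives the first assertion.

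Let $F_r$ be the $\A^1$-homotopy fiber of $\mathrm{BGL}_r\to\mathrm{BGL}$. By \cite[\S4]{Du}, for $r\geqslant2$ we have $\pi_i^{\A^1}F_r=0$ for $i<r$, while $\pi_r^{\A^1}F_r$ is $\mathbf{K}^{\mathrm{MW}}_{r+1}$ for $r$ even and $\mathbf{K}^{\mathrm{M}}_{r+1}$ for $r$ odd. There is an $\A^1$-homotopy fiber sequence
\[\GL_{2n}/\GL_n\to F_n\to F_{2n}.\]
Since $n+1<2n$ for $n\geqslant2$, the first map is an isomorphism on $\pi_i^{\A^1}$ for $i\leqslant n$. So $\GL_{2n}/\GL_n$ is $\A^1$-$(n-1)$-connected, and in particular $\A^1$-simply connected. As $X$ has Nisnevich cohomological dimension at most $n$, the Postnikov tower gives
\[[X,\GL_{2n}/\GL_n]_{\A^1}\cong\mathrm{H}^n(X;\pi_n^{\A^1}F_n).\qedhere\]
\end{proof}

\end{document}
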